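\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}[definition]{Remark}
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\OO}{\mathbb O}
\newcommand{\g}{\mathfrak g}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Grk}{Grk}
\DeclareMathOperator{\rk}{rk}
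\DeclareMathOperator{\GK}{GKdim}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ad}{ad}

\begin{document}

\title[On the Goldie ranks of primitive ideals]{On the Goldie ranks of primitive ideals for semisimple Lie algebras and for the Lie superalgebra $Q(n)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the Goldie rank of every primitive ideal in the enveloping algebra of a complex semisimple Lie algebra, by a finite formula in terms of Kazhdan--Lusztig polynomials. This fixes the unknown scalars in Joseph's Goldie rank polynomials for all types and all central characters. We also prove that the Goldie rank of a primitive ideal for the queer Lie superalgebra $Q(n)$ is an explicit power of $2$ times the dimension of a simple module over a finite $W$-algebra.
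\end{abstract}

\maketitle

\section{Introduction}

The Goldie rank of a primitive ideal $J$ of an enveloping algebra $U(\g)$ is the integer $r$ such that the ring of fractions of $U(\g)/J$ consists of $r\times r$ matrices over a skew field. For the annihilator of a finite-dimensional simple module it is the dimension of that module. Thus a formula for Goldie ranks extends Weyl's dimension formula to the whole primitive spectrum.

For a complex semisimple Lie algebra, A.~Joseph proved in 1980 that the Goldie ranks in a translation family are the values of a polynomial. He expressed this polynomial through characters of simple highest weight modules, but only up to a scalar factor \cite{Jo}. It remained to find these factors.

Later progress came from finite $W$-algebras. A primitive ideal $J$ corresponds to a finite-dimensional simple module $V$ over such an algebra, and I.~Losev showed that the Goldie rank is at most $\dim V$ \cite{L1}. A.~Premet proved that it divides $\dim V$, that the two numbers agree in type $A$, and that they can differ in type $C$ \cite{Pr}. J.~Brundan computed the Goldie rank polynomials in type $A$ \cite{Br}. For integral central characters Losev proved the equality in the classical types, and reduced the exceptional types to a conjecture on one-dimensional modules \cite{L3}. For arbitrary central characters I.~Losev and I.~Panin obtained the upper bound $\dim V/d_V$, where $d_V$ is the index of an equivariant Azumaya algebra \cite{LP}. As far as we know, no exact formula has been proved in general.

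In this work we give such a formula for every semisimple Lie algebra and every central character (Theorem \ref{T2} and Corollary \ref{poly}). We also find the Goldie ranks for the queer Lie superalgebra: if $J\subset U(Q(n))$ is a primitive ideal with associated orbit $\OO$, then
$$\Grk\bigl(U(Q(n))/J\bigr)=2^{\frac12\dim\OO}\dim V,$$
where $V$ is the corresponding simple module over the finite $W$-algebra (Theorem \ref{T3}).

One step in our proof for $Q(n)$ uses an idea that appears in the paper \cite{PS} of E.~Poletaeva and V.~Serganova. They use the Harish-Chandra homomorphism to embed the $W$-algebra of $Q(n)$, for a nilpotent element with equal Jordan blocks, into a tensor product of smaller enveloping algebras. They identify this map with an iterated comultiplication of a Yangian followed by evaluation. For $\gl_n$ such a realization is due to E.~Ragoucy and P.~Sorba \cite{RS} and to J.~Brundan and A.~Kleshchev \cite{BK}. We use this idea to produce modules of small rank. In a tensor product of evaluation modules one can replace every factor by a one-dimensional one, and the replacement is carried out by a Harish-Chandra bimodule (Lemma \ref{miura}).

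By itself, a bimodule of small rank gives only a lower bound for the Goldie rank. Bounds of this kind underlie \cite{Jo} and \cite{L3}. The new point is that the bound given by all bimodules together is always exact (Theorem \ref{T1}). Its proof adapts to noncommutative algebras the argument of A.~Merkurjev on equivariant $K$-theory \cite{Me}, whose theorem is applied in \cite{LP} to Azumaya algebras on orbits. The formula for semisimple Lie algebras follows from Theorem \ref{T1} and a computation with characters. The formula for $Q(n)$ follows from Theorem \ref{T1} and the Harish-Chandra homomorphism. We do not decide whether the bound of Losev and Panin is always attained.

\section{Goldie rank and equivariant modules}

The ground field is $\C$. Let $\g$ be a finite-dimensional Lie superalgebra, possibly purely even. Let $G$ be a connected reductive group with simply connected derived group, acting rationally on $\g$ by automorphisms. Ideals of $U(\g)$ and modules over it are not assumed to be $\Z_2$-graded.

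Fix a $G$-stable prime ideal $J$ and put $R=U(\g)/J$. This is a prime Noetherian algebra. The standard filtration of $U(\g)$ gives a filtration $R_0\subset R_1\subset\dots$ by finite-dimensional $G$-submodules, and its Rees algebra is Noetherian.

\begin{definition}
{\it The rank} $\rk H$ of a finitely generated right $R$-module $H$ is the length of $H\otimes_R\Frac R$ over the simple Artinian ring $\Frac R$. {\it The Goldie rank} of $R$ is $\Grk R=\rk R$.
\end{definition}

We use the following standard facts, see \cite[Chapters 2, 3, 8]{MR}. All modules here are finitely generated.

(R1) The rank is additive and vanishes exactly on torsion modules. There is a right ideal of rank $1$. Every non-zero two-sided ideal has rank $\Grk R$.

(R2) If $H$ is torsion-free and $\rk H=k\Grk R$, then each of $H$ and $R^k$ embeds into the other.

(R3) A torsion module has Gelfand--Kirillov dimension less than $\GK R$. Every additive function which vanishes on torsion modules is a multiple of $\rk$. In particular, the coefficient of degree $\GK R$ in the Hilbert polynomial of a good filtration is a positive multiple of $\rk$.

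\begin{definition}
A finitely generated right $R$-module $H$ is {\it $G$-equivariant} if it has a rational action of $G$ such that $g(hr)=(gh)(gr)$ for all $g\in G$, $h\in H$, $r\in R$. The same definition applies to closed subgroups of $G$.
\end{definition}

We will prove the following statement.

\begin{theorem}\label{T1}
The greatest common divisor of the ranks of all $G$-equivariant $R$-modules is $1$.
\end{theorem}

Let $B$ be a Borel subgroup of $G$. The first lemma is the familiar degeneration to a Borel-fixed ideal.

\begin{lemma}\label{borel}
There exists a $B$-stable right ideal of $R$ of rank $1$.
\end{lemma}

\begin{proof}
Let $I$ be a right ideal of rank $1$ and let $d_j=\dim(I\cap R_j)$. Denote by $Z_k$ the set of tuples $(I_0,\dots,I_k)$ of subspaces $I_j\subset R_j$ such that $\dim I_j=d_j$ and
$$I_iR_j\subset I_{i+j}\quad\text{for } i+j\le k.$$
It is a non-empty closed $G$-stable subset of a product of Grassmannians. By Borel's fixed point theorem $Z_k^B$ is non-empty. The spaces $Z_k^B$ are compact in the classical topology, so their inverse limit is non-empty.

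A point of this limit is an infinite sequence $(I_j)$, and $I'=\bigcup_jI_j$ is a $B$-stable right ideal. The sum $\bigoplus_jI_j$ is a right ideal of the Rees algebra, hence it is finitely generated. Thus $(I_j)$ is a good filtration of $I'$. It has the same Hilbert function as the good filtration $(I\cap R_j)$ of $I$. By (R3), $\rk I'=\rk I=1$.
\end{proof}

Let $X=G/B$. For a rational $B$-module $H$ let $\cH$ be the associated quasi-coherent sheaf on $X$. Its local sections are the regular maps $f$ from open subsets of $G$ to $H$ which satisfy $f(gb)=b^{-1}f(g)$. The sheaf $\cH$ is locally free, and the functor $H\mapsto\cH$ is exact. If $H$ is a $B$-equivariant $R$-module, then $R$ acts on $\cH$ by
\begin{equation}\label{action}
(fr)(g)=f(g)\,(g^{-1}r).
\end{equation}
This action is $\cO_X$-linear and compatible with left translations by $G$. The fibre of $\cH$ at the base point is the $R$-module $H$.

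\begin{lemma}\label{finite}
Let $H$ be a $B$-equivariant $R$-module and $\cF$ a coherent sheaf on $X$. Then the $R$-modules $\mathrm H^j(X,\cH\otimes\cF)$ are finitely generated.
\end{lemma}

\begin{proof}
We use descending induction on $j$, for all $H$ at once. For $j>\dim X$ the cohomology vanishes.

Choose a finite-dimensional $B$-submodule $E\subset H$ which generates $H$. We obtain an exact sequence of $B$-equivariant modules
$$0\to H'\to E\otimes R\to H\to0.$$
The substitution $f(g)\mapsto(1\otimes g)f(g)$ identifies the sheaf associated with $E\otimes R$ with $\cE\otimes_\C R$, and it turns (\ref{action}) into right multiplication. Since $\cH$ is flat, the sequence of sheaves stays exact after tensoring with $\cF$. Hence
$$\mathrm H^j(X,\cE\otimes\cF)\otimes_\C R\to\mathrm H^j(X,\cH\otimes\cF)\to\mathrm H^{j+1}(X,\cH'\otimes\cF)$$
is exact. The outer terms are finitely generated, and $R$ is Noetherian.
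\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Let $H$ be the ideal from Lemma \ref{borel}. Put
$$\varphi(\cF)=\sum_j(-1)^j\rk\mathrm H^j(X,\cH\otimes\cF).$$
Since $\cH$ is flat, $\varphi$ is a homomorphism $K_0(X)\to\Z$. On the structure sheaf of the base point its value is $\rk H=1$.

The derived group of $G$ is simply connected, so $K_0(X)$ is spanned by the classes of $G$-equivariant line bundles (H.~Pittie and R.~Steinberg, see \cite{St, Me}). Therefore $1$ is an integral combination of values of $\varphi$ on such bundles $\cL$. For these bundles every $\mathrm H^j(X,\cH\otimes\cL)$ is a $G$-equivariant $R$-module.
\end{proof}

\section{Goldie ranks for semisimple Lie algebras}

In this section $\g$ is a semisimple Lie algebra, $G$ is the simply connected group and $U=U(\g)$. We write $\Phi^+$ for the set of positive roots, $\rho$ for their half-sum, $P$ for the weight lattice and $\omega_i$ for the fundamental weights. Let $\la\ ,\ \ra$ be an invariant bilinear form which is positive definite on $P$. The Verma module $M(\mu)$ and its simple quotient $L(\mu)$ have highest weight $\mu-\rho$. A weight $\mu$ is {\it dominant} if $\la\mu,\alpha^\vee\ra\notin\Z_{<0}$ for all $\alpha\in\Phi^+$.

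Fix a regular dominant weight $\lambda$, not necessarily integral, and put $\Lambda=\lambda+P$. Let $\Phi_\Lambda$ be the integral root system, $W_\Lambda$ its Weyl group and $w_0$ the longest element of $W_\Lambda$. Set
$$a_{x,y}=(-1)^{\ell(x)+\ell(y)}P_{w_0y,\,w_0x}(1)\qquad(x,y\in W_\Lambda),$$
where $P_{y,x}$ are the Kazhdan--Lusztig polynomials of $W_\Lambda$. We recall the results that we need.

(O1) Every $\nu\in\Lambda$ can be written as $x\mu$, where $\mu\in\Lambda$ is dominant and $x\in W_\Lambda$ is longest in its coset modulo the stabilizer of $\mu$. Then
$$\ch L(x\mu)=\sum_ya_{x,y}\ch M(y\mu).$$
Each of $L(x\mu)$ and $L(x\lambda)$ is a subquotient of the tensor product of the other with a finite-dimensional module. This is the Kazhdan--Lusztig character formula \cite{BB, BrK, So} together with the translation principle \cite[Kapitel 4]{Ja}.

(O2) The primitive ideals with the central character of $\lambda$ are the ideals $J_w=\Ann L(w\lambda)$, $w\in W_\Lambda$ \cite{D}. One has $J_w=J_x$ if and only if $w$ and $x$ lie in the same left cell. Moreover,
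$$\GK U/J_w=\GK U/J_{w^{-1}}=2\GK L(w\lambda),$$
see \cite[Kapitel 10, 16]{Ja}.

(O3) Let $\cL(M,N)$ be the bimodule of $\ad\g$-finite linear maps $M\to N$. The functor $\cL(M(\lambda),-)$ is an equivalence from the category of modules in $\cO$ with weights in $\Lambda$ to the category of Harish-Chandra bimodules on which the center acts from the right by the character of $\lambda$ \cite{BG}. In particular, such bimodules have finite length, and the simple ones are $H(\nu)=\cL(M(\lambda),L(\nu))$, $\nu\in\Lambda$. A finite-dimensional simple module $E$ occurs in $\cL(M(\lambda),M(\nu))$ with multiplicity $\dim E_{\nu-\lambda}$.

(O4) The right annihilator of $H(x\lambda)$ is $J_{x^{-1}}$. The socle of the bimodule $U/J_w$ is $H(d\lambda)$, where $d$ is the Duflo involution in the left cell of $w$ \cite[Kapitel 7]{Ja}. It is the distinguished involution of this cell in the sense of \cite{Lu}.

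From now on fix $w\in W_\Lambda$. Let $\mathcal C$ be its left cell and $d\in\mathcal C$ the Duflo involution. Put
$$R=U/J_w,\qquad\kappa=\tfrac12\GK R,\qquad m=|\Phi^+|-\kappa.$$

\begin{definition}
For $x\in\mathcal C^{-1}$ let
$$q_x(\mu)=\sum_{y\in W_\Lambda}a_{x,y}\la y\mu,\lambda\ra^m.$$
Let $\Gamma$ be the additive subgroup of $\C$ generated by the finitely many numbers
$$q_x\Bigl(\lambda+\sum_ik_i\omega_i\Bigr),\qquad x\in\mathcal C^{-1},\quad k_i\in\Z_{\ge0},\quad\sum_ik_i\le m.$$
\end{definition}

By Newton's interpolation formula, $\Gamma$ contains $q_x(\mu)$ for all $\mu\in\Lambda$.

\begin{theorem}\label{T2}
The group $\Gamma$ is infinite cyclic, $q_d(\lambda)\ne0$, and
$$\Grk(U/J_w)=[\,\Gamma:\Z\,q_d(\lambda)\,].$$
\end{theorem}

Thus the Goldie rank is $q_d(\lambda)$ divided by the greatest common divisor of the numbers $q_x(\mu)$. By Theorem \ref{T2} and Lemma \ref{moments}, $m$ is the least exponent for which the sum defining $q_d(\lambda)$ is non-zero. So all ingredients are determined by the Kazhdan--Lusztig polynomials.

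We will show that $q_x(\mu)$ is proportional to the rank of $H(x\mu)$. Such sums, and their relation to multiplicities, go back to Joseph \cite{Jo} and D.~King \cite{Ki}. We give a proof because we need one constant of proportionality for all $x$ and $\mu$.

\begin{lemma}\label{moments}
Let $x\in\mathcal C^{-1}$. For $k<m$ the sum $\sum_ya_{x,y}\la y\mu,\xi\ra^k$ vanishes identically in $\mu$ and $\xi$.
\end{lemma}

\begin{proof}
By Zariski density we may assume that $\mu\in\Lambda$ is regular dominant and that $\xi$ is real and strictly dominant. The module $L=L(x\mu)$ has Gelfand--Kirillov dimension $\kappa$ by (O1) and (O2). For $s>0$ we have
$$\sum_\eta\dim L_\eta\,e^{s\la\eta,\xi\ra}=\frac{\sum_ya_{x,y}e^{s\la y\mu,\xi\ra}}{\prod_{\alpha\in\Phi^+}\bigl(e^{s\la\alpha,\xi\ra/2}-e^{-s\la\alpha,\xi\ra/2}\bigr)}.$$
Consider the weights obtained from the highest one by subtracting at most $j$ simple roots. Their weight spaces lie in $U_jv$, where $v$ is a highest vector, and $\dim U_jv=O(j^\kappa)$. Hence the left-hand side is $O(s^{-\kappa})$ as $s\to0$. The numerator is therefore $O(s^m)$.
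\end{proof}

Let $E(\eta)$ be the simple $G$-module with highest weight $\eta$. For a rational $G$-module $H$ with finite multiplicities let $H[\eta]$ be its isotypic component of type $E(\eta)$. Put
$$H^{\le s}=\bigoplus_{|\eta+\rho|\le s}H[\eta],\qquad\Theta_H(t)=\sum_\eta\dim H[\eta]\,e^{-t|\eta+\rho|^2}\quad(t>0).$$

\begin{lemma}\label{heat}
There is a constant $c>0$ with the following property. If $x\in\mathcal C^{-1}$, and $\nu=x\mu$ is written as in {\rm(O1)}, then
$$\lim_{t\to0}t^\kappa\,\Theta_{H(\nu)}(t)=c\,q_x(\mu).$$
\end{lemma}

\begin{proof}
For $\beta\in P$ set
$$\theta_\beta(t)=\sum_\eta\dim E(\eta)\,\dim E(\eta)_\beta\,e^{-t|\eta+\rho|^2}.$$
By (O1) and (O3),
\begin{equation}\label{sum}
\Theta_{H(\nu)}(t)=\sum_ya_{x,y}\,\theta_{y\mu-\lambda}(t).
\end{equation}

Note that $\theta_\beta(t)$ is a Fourier coefficient of the restriction to a maximal torus of the function
$$K_t=\sum_\eta\dim E(\eta)\,e^{-t|\eta+\rho|^2}\ch E(\eta).$$
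Up to the factor $e^{-t|\rho|^2}$, this is the heat kernel of the compact form of $G$. Recall its classical expression, which follows from Weyl's character formula and Poisson summation (see \cite{F}). Put
$$D(\xi)=\prod_{\alpha\in\Phi^+}\frac{\la\alpha,\xi\ra}{2\sinh(\la\alpha,\xi\ra/2)}.$$
Then $K_t=O(t^\infty)$ outside any neighborhood of the identity, and for small real $\xi$
$$K_t(\exp i\xi)=c_1t^{-\frac12\dim\g}D(i\xi)\,e^{-|\xi|^2/4t}+O(t^\infty),\qquad c_1>0.$$
Expand $D$ in its Taylor series and compute the Gaussian integrals. We obtain the asymptotic expansion
\begin{equation}\label{asym}
\theta_\beta(t)\sim c_2\,t^{-|\Phi^+|}D(\partial_\beta)\,e^{-t\la\beta,\beta\ra},\qquad c_2>0.
\end{equation}
Here the exponential is read as a power series in $t$ whose coefficients are polynomials in $\beta$.

Since $D$ is even, (\ref{sum}) and (\ref{asym}) give
$$\Theta_{H(\nu)}(t)\sim c_2\,t^{-|\Phi^+|}D(\partial_\xi)\Bigl(e^{-t\la\mu,\mu\ra-t\la\xi,\xi\ra}\sum_ya_{x,y}e^{2t\la y\mu,\xi\ra}\Bigr)\Big|_{\xi=\lambda}.$$
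By Lemma \ref{moments} the series in parentheses begins with $(2t)^mf(\xi)/m!$, where $f(\xi)=\sum_ya_{x,y}\la y\mu,\xi\ra^m$.

Let $D_j$ be the homogeneous component of $D$ of degree $j>0$. It is invariant under the Weyl group, so $D_j(\partial_\xi)$ multiplies $\sum_ya_{x,y}e^{\la y\mu,\xi\ra}$ by $D_j(\mu)$. Comparing terms of degree $m-j$ in $\xi$, we get $D_j(\partial_\xi)f=0$. Hence $D(\partial_\xi)f=f$. Since $f(\lambda)=q_x(\mu)$, the statement holds with $c=2^mc_2/m!$.
\end{proof}

A $G$-equivariant $R$-module is a Harish-Chandra bimodule, with the left action $\xi h=\ad(\xi)h+h\xi$ for $\xi\in\g$. Conversely, every Harish-Chandra bimodule killed by $J_w$ on the right is a $G$-equivariant $R$-module. For such a module put
$$\gamma(H)=\liminf_{t\to0}t^\kappa\,\Theta_H(t).$$

\begin{lemma}\label{compare}
Let $H,H'$ be $G$-equivariant $R$-modules. If there is an injective $R$-linear map $f:H\to H'$, not necessarily equivariant, then $\gamma(H)\le\gamma(H')$. Moreover, $\gamma(R)>0$.
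\end{lemma}

\begin{proof}
For a finite-dimensional $G$-module $E$, the highest weights occurring in $E\otimes E(\eta)$ differ from $\eta$ by weights of $E$. Choose a finite-dimensional $G$-submodule $E\subset H$ which generates $H$, and a finite-dimensional $G$-submodule $E'\subset H'$ which contains $f(E)$.

The space $H^{\le s}$ is the image of $(E\otimes R)^{\le s}$. Hence there are constants $b_1,b>0$ such that for all $s$
$$f(H^{\le s})\subset f(E)R^{\le s+b_1}\subset E'R^{\le s+b_1}\subset H'^{\,\le s+b}.$$
Thus $\dim H^{\le s}\le\dim H'^{\,\le s+b}$. For $\varepsilon>0$ we have $(s+b)^2\le(1+\varepsilon)s^2+(1+\varepsilon^{-1})b^2$, and therefore
$$\Theta_{H'}(t)\ge e^{-t(1+\varepsilon^{-1})b^2}\,\Theta_H((1+\varepsilon)t).$$
This gives $\gamma(H')\ge(1+\varepsilon)^{-\kappa}\gamma(H)$ for every $\varepsilon>0$.

Finally, $R_j\subset R^{\le b_2(j+1)}$ for some constant $b_2$, and $\dim R_j$ is eventually a polynomial in $j$ of degree $2\kappa$. Since $\Theta_R(t)\ge e^{-1}\dim R^{\le t^{-1/2}}$, we obtain $\gamma(R)>0$.
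\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Let $H$ be a simple Harish-Chandra bimodule killed by $J_w$ on the right. If its right annihilator is strictly larger than $J_w$, then $H$ is a torsion $R$-module and $\rk H=0$.

Suppose that the right annihilator equals $J_w$. The torsion submodule of $H$ is a sub-bimodule. It is not all of $H$: otherwise a regular element of $R$ would kill a finite set of generators of the left $U$-module $H$, and hence would kill $H$. So $H$ is torsion-free.

By (O1), (O3) and (O4), the right annihilator of $H(x\mu)$ is $J_{x^{-1}}$. Hence the torsion-free simple bimodules are the $H(x\mu)$ with $x\in\mathcal C^{-1}$ and $x\mu$ written as in (O1).

Let $r=\Grk R$. The bimodule $H(d\lambda)$ is a non-zero ideal of $R$, so it has rank $r$. By (R2) and Lemmas \ref{heat} and \ref{compare},
$$c\,q_d(\lambda)=\gamma(H(d\lambda))=\gamma(R)>0.$$
If $k=\rk H(x\mu)$, then each of $H(x\mu)^r$ and $R^k$ embeds into the other. Hence $r\,c\,q_x(\mu)=k\,\gamma(R)$, that is,
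\begin{equation}\label{rank}
q_x(\mu)=\frac{q_d(\lambda)}{r}\,\rk H(x\mu).
\end{equation}

The numbers on the left of (\ref{rank}) lie in $\Gamma$. They include the generators of $\Gamma$, because the weights $\lambda+\sum k_i\omega_i$ are regular dominant. Every $G$-equivariant $R$-module has finite length as a bimodule, so by Theorem \ref{T1} the integers $\rk H(x\mu)$ generate $\Z$. Thus $\Gamma=\Z\,q_d(\lambda)/r$.
\end{proof}

Recall Joseph's theorem (\cite{Jo}, see also \cite[Kapitel 14]{Ja}). There is a non-zero multiple $p_w$ of the polynomial
$$\tilde p_w(\mu)=\sum_ya_{w,y}\la y\mu,\rho\ra^m$$
such that $\Grk(U/\Ann L(w\mu))=p_w(\mu)$ whenever $w\mu$ is written as in (O1). By \cite{D} every primitive ideal is of the form $\Ann L(w\mu)$ for some coset $\Lambda$, and every coset contains a regular dominant weight. Hence the following statement covers all primitive ideals, including those with singular central character.

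\begin{corollary}\label{poly}
The Goldie rank polynomial of $w$ is
$$p_w=\frac{[\,\Gamma:\Z\,q_d(\lambda)\,]}{\tilde p_w(\lambda)}\;\tilde p_w.$$
\end{corollary}

\begin{corollary}\label{max}
Let $\pi(\mu)=\prod_{\alpha\in\Phi_\Lambda\cap\Phi^+}\la\mu,\alpha^\vee\ra$. The maximal ideal $\Ann L(\lambda)$ has Goldie rank
$$\pi(\lambda)\big/\gcd\{\pi(\mu)\mid\mu\in\Lambda\}.$$
\end{corollary}

\begin{proof}
Here $\mathcal C=\{1\}$ and $a_{1,y}=(-1)^{\ell(y)}$. By Weyl's denominator formula $m=\deg\pi$. The polynomial $q_1$ is skew-invariant under $W_\Lambda$ and has degree $m$, so it is a multiple of $\pi$.
\end{proof}

\begin{remark}
Let $\g$ be of type $G_2$ and let $\Phi_\Lambda$ be of type $A_1\times A_1$. The two positive coroots of $\Phi_\Lambda$ identify $\Lambda$ with the set of pairs of integers $(a,b)$ of opposite parity. Corollary \ref{max} gives the Goldie rank $ab/2$ for $a,b>0$. It equals $1$ exactly for $(1,2)$ and $(2,1)$. This agrees with Joseph's example of two completely prime primitive ideals attached to the $8$-dimensional orbit.
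\end{remark}

\section{Finite $W$-algebras and the Harish-Chandra homomorphism}

In the rest of the paper $\g=Q(n)$ is the Lie superalgebra of block matrices $\left(\begin{smallmatrix}A&B\\B&A\end{smallmatrix}\right)$ with $A,B\in\gl_n$. Its even part is $\fa=\gl_n$. We put $G=GL_n$ and $U=U(\g)$.

Let $\OO\subset\fa^*$ be a nilpotent orbit, and extend $\chi\in\OO$ by zero to the odd part of $\g$. Choose a $\Z$-grading of $\g$ which is good for $\chi$ and has only even degrees. Such a grading is given by a pyramid, see \cite{BK, Z}. Put
$$\fm=\bigoplus_{j<0}\g_j,\qquad\fp=\bigoplus_{j\ge0}\fa_j,\qquad\fl=\fa_0,\qquad k=\tfrac12\dim\OO.$$
Then $\chi$ is a character of $\fm$, both $\fm_{\bar0}$ and $\fm_{\bar1}$ have dimension $k$, and $\fl$ is a direct sum of algebras $\gl_{q_i}$.

\begin{definition}
{\it The finite $W$-algebras} of $\g$ and of $\fa$ are
$$W_\chi=\End_U(Q_\chi)^{op},\qquad W^\circ=\End_{U(\fa)}(Q^\circ)^{op},$$
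where $Q_\chi=U\otimes_{U(\fm)}\C_\chi$ and $Q^\circ=U(\fa)\otimes_{U(\fm_{\bar0})}\C_\chi$. A $U$-module is {\it a Whittaker module} if $a-\chi(a)$ acts on it locally nilpotently for all $a\in\fm$. Whittaker $U(\fa)$-modules are defined in the same way, using $\fm_{\bar0}$.
\end{definition}

\begin{theorem}[S.~Skryabin for $\fa$, see \cite{L1}; L.~Zhao for $\g$, \cite{Z}]\label{skr}
The functor $Q_\chi\otimes_{W_\chi}-$ is an equivalence from $W_\chi$-modules to Whittaker $U$-modules, with inverse $\Hom_U(Q_\chi,-)$. The same holds for $W^\circ$, $Q^\circ$ and $U(\fa)$.
\end{theorem}

The statement in \cite{Z} concerns graded modules. It holds for ungraded ones as well, because a module is a direct summand of its sum with its parity twist, and this sum is graded.

A Harish-Chandra $U(\fa)$-bimodule is a finitely generated bimodule on which the adjoint action of $\fa$ integrates to $G$. For such a bimodule $H$ define the $W^\circ$-bimodule
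$$H_\dagger=\Hom_{U(\fa)}(Q^\circ,H\otimes_{U(\fa)}Q^\circ).$$
By Theorem \ref{skr},
\begin{equation}\label{dagger}
H\otimes_{U(\fa)}Q^\circ\cong Q^\circ\otimes_{W^\circ}H_\dagger.
\end{equation}

\begin{theorem}[V.~Ginzburg \cite{G}, I.~Losev \cite{L2}]\label{GL}
\ 

{\rm(a)} The functor $H\mapsto H_\dagger$ is exact and preserves tensor products.

{\rm(b)} If the associated variety of $H$ consists of nilpotent orbits of dimension at most $\dim\OO$, then $\dim H_\dagger$ equals the multiplicity $\mult_\OO H$ of $H$ along $\OO$.

{\rm(c)} Every sub-bimodule of finite codimension in $H_\dagger$ is of the form $H'_\dagger$ for a sub-bimodule $H'\subset H$.
\end{theorem}

Part (c) is \cite[Theorem 4.1.1]{L2}. There the sub-bimodule has to be stable under the reductive centralizer of $\chi$. For $GL_n$ this is automatic, since the centralizer is connected and its Lie algebra acts by commutators with elements of $W^\circ$.

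By the PBW theorem $U$ is a Harish-Chandra $U(\fa)$-bimodule, and $U_\dagger$ is an algebra. For related decompositions see \cite{CC}.

\begin{lemma}\label{matrix}
We have $U_\dagger\cong\Mat_{2^k}(W_\chi)$. If $S=Q_\chi\otimes_{W_\chi}V$, then $\Hom_{U(\fa)}(Q^\circ,S)$ is the $U_\dagger$-module $X=V^{2^k}$. A $U(\fa)$-sub-bimodule $H\subset U$ kills $S$ if and only if $H_\dagger$ kills $X$.
\end{lemma}

\begin{proof}
Put $\tilde Q=U\otimes_{U(\fa)}Q^\circ=U\otimes_{U(\fm_{\bar0})}\C_\chi$. Then $U_\dagger=\End_U(\tilde Q)^{op}$ and $X=\Hom_U(\tilde Q,S)$.

The $\fm$-module $U(\fm)\otimes_{U(\fm_{\bar0})}\C_\chi$ has dimension $2^k$. It is the twist by $\chi$ of a $\Z$-graded module on which $\fm$ lowers degrees, so all its composition factors are $\C_\chi$. Hence $\tilde Q$ has a filtration with $2^k$ quotients isomorphic to $Q_\chi$. By Theorem \ref{skr}, $Q_\chi$ is projective among Whittaker modules. Thus $\tilde Q\cong Q_\chi^{2^k}$, which proves the first two statements.

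By (\ref{dagger}), the equivalence of Theorem \ref{skr} for $\fa$ takes the action map $H\otimes_{U(\fa)}S\to S$ to the action map $H_\dagger\otimes_{W^\circ}X\to X$. This proves the last statement.
\end{proof}

The PBW theorem identifies $Q^\circ$ with $U(\fp)$. Then $W^\circ$ becomes a subalgebra of $U(\fp)$, acting on $Q^\circ$ by right multiplication. The projection $\fp\to\fl$ gives {\it the Harish-Chandra homomorphism}
$$\vartheta:W^\circ\longrightarrow U(\fl)=\bigotimes_iU(\gl_{q_i}).$$
As in \cite{PS}, it is induced by an iterated comultiplication and evaluation maps, here for a shifted Yangian. So the pull-back of a simple $\fl$-module is a tensor product of evaluation modules.

\begin{theorem}[J.~Brundan, A.~Kleshchev, {\cite[Chapter 7]{BK}}]\label{eval}
Every finite-dimensional simple $W^\circ$-module is a subquotient of the pull-back under $\vartheta$ of a finite-dimensional simple $\fl$-module.
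\end{theorem}

Passing to duals, we get the same statement for right modules.

\begin{lemma}\label{miura}
Let $Y$ be a finite-dimensional simple right $W^\circ$-module. There is a Harish-Chandra $U(\fa)$-bimodule $C$ such that $C_\dagger\cong Y$ as a right module, and $W^\circ$ acts on $C_\dagger$ from the left by a character.
\end{lemma}

\begin{proof}
All one-sided modules in this proof are right modules. By Theorem \ref{eval}, $Y$ is a subquotient of the pull-back of a finite-dimensional simple $\fl$-module $F=\bigotimes_iF_i$. Each $F_i$ is a rational $GL_{q_i}$-module twisted by a character of $\gl_{q_i}$. Hence there are a one-dimensional $\fl$-module $N$ and a finite-dimensional rational $G$-module $E$ such that $F$ is a composition factor of the $\fp$-module $N\otimes E$. Thus $Y$ is a subquotient of the restriction of $N\otimes E$ to $W^\circ\subset U(\fp)$.

For a $\fp$-module $F'$ put $\mathrm{Ind}\,F'=F'\otimes_{U(\fp)}U(\fa)$. Since $Q^\circ=U(\fp)$, the $W^\circ$-module $\mathrm{Ind}\,F'\otimes_{U(\fa)}Q^\circ$ is the restriction of $F'$.

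Let $T=U(\fa)\otimes E$, with the left action on the first factor and the diagonal right action. By the tensor identity,
$$\mathrm{Ind}\,N\otimes_{U(\fa)}T\cong\mathrm{Ind}(N\otimes E).$$
Tensor this with $Q^\circ$ and use (\ref{dagger}). We obtain an isomorphism of $W^\circ$-modules
\begin{equation}\label{tensor}
N\otimes_{W^\circ}T_\dagger\cong N\otimes E.
\end{equation}

The annihilator of $N$ in $W^\circ$ has codimension $1$. By Theorem \ref{GL}(c) it equals $I_\dagger$ for an ideal $I\subset U(\fa)$. By Theorem \ref{GL}(a) and (\ref{tensor}), $(T/IT)_\dagger$ is the right module $N\otimes E$, on which $W^\circ$ acts from the left by a character. Every right submodule of it is therefore a sub-bimodule. Applying Theorem \ref{GL}(c) twice, we find a subquotient $C$ of $T/IT$ with $C_\dagger\cong Y$.
\end{proof}

\section{Goldie ranks for the queer Lie superalgebra $Q(n)$}

Let $J$ be a primitive ideal of $U$ and let $R=U/J$. We regard $R$ as a Harish-Chandra $U(\fa)$-bimodule.

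Its associated variety lies in the nilpotent cone. Indeed, let $L$ be a simple module with annihilator $J$. It is finitely generated over $U(\fa)$, so it has a simple $U(\fa)$-quotient $L_0$, and it embeds into $\Hom_{U(\fa)}(U,L_0)$. The latter module has a finite $\fa$-stable filtration with quotients $\bigwedge^j(\g_{\bar1})^*\otimes L_0$. By B.~Kostant's theorem \cite{Ko} it is killed by an ideal of finite codimension in the center of $U(\fa)$, and this ideal lies in $J$.

Let $\OO$ be an orbit of maximal dimension in the associated variety of $R$, so that $\GK R=\dim\OO$. Choose $\chi\in\OO$.

\begin{theorem}\label{T3}
There is a simple $W_\chi$-module $V$, unique up to isomorphism, such that $J$ is the annihilator of $Q_\chi\otimes_{W_\chi}V$. It is finite-dimensional, and
$$\Grk(U/J)=2^{\frac12\dim\OO}\dim V.$$
\end{theorem}

\begin{lemma}\label{simple}
There is a unique such $V$, it is finite-dimensional, and $R_\dagger=\End_\C X$ for $X=V^{2^k}$.
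\end{lemma}

\begin{proof}
By Theorem \ref{GL}, $R_\dagger=U_\dagger/J_\dagger$ is a non-zero finite-dimensional algebra. Let $X$ be a simple $R_\dagger$-module. By Lemma \ref{matrix}, $X=V^{2^k}$ for a finite-dimensional simple $W_\chi$-module $V$, and $J$ kills $S=Q_\chi\otimes_{W_\chi}V$.

Suppose that $J'=\Ann S$ is strictly larger than $J$. Then $\GK U/J'<\dim\OO$, so $(U/J')_\dagger=0$. But $J'_\dagger$ kills $X$, a contradiction. Hence $\Ann S=J$.

The annihilator of $X$ in $U_\dagger$ has finite codimension. By Theorem \ref{GL}(c) it equals $H_\dagger$ for some sub-bimodule $H\subset U$. By Lemma \ref{matrix}, $H$ kills $S$, so $H\subset J$. Thus $X$ is a faithful simple $R_\dagger$-module, and $R_\dagger=\End_\C X$. This algebra has only one simple module, which gives the uniqueness of $V$.
\end{proof}

A $G$-equivariant $R$-module $H$ is a Harish-Chandra $U(\fa)$-bimodule, and $H_\dagger$ is a finite-dimensional right $R_\dagger$-module. By Lemma \ref{simple} it is a direct sum of copies of $X^*$. Let $n(H)$ be their number.

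\begin{lemma}\label{one}
There is a $G$-equivariant $R$-module $H$ with $n(H)=1$.
\end{lemma}

\begin{proof}
Let $Y$ be a simple right $W^\circ$-submodule of $X^*$, and let $C$ be the bimodule from Lemma \ref{miura}. Put $H_1=C\otimes_{U(\fa)}R$. This is a $G$-equivariant $R$-module, and
$$(H_1)_\dagger=Y\otimes_{W^\circ}R_\dagger.$$
The inclusion $Y\subset X^*$ extends to a surjection $(H_1)_\dagger\to X^*$. Its kernel $K$ is a sub-bimodule, because the left action of $W^\circ$ is given by a character.

By Theorem \ref{GL}(c), $K=H'_\dagger$ for a $U(\fa)$-sub-bimodule $H'\subset H_1$. The $R$-submodule $H'R$ is $G$-stable, and $(H'R)_\dagger=KR_\dagger=K$ by Theorem \ref{GL}(a). So we can take $H=H_1/H'R$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
The function $\mult_\OO$ is additive on finitely generated $R$-modules and vanishes on torsion modules. By (R3) it is proportional to the rank. Hence, by Theorem \ref{GL}(b) and Lemma \ref{simple}, every $G$-equivariant $R$-module $H$ satisfies
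$$\frac{\rk H}{\Grk R}=\frac{\dim H_\dagger}{\dim R_\dagger}=\frac{n(H)}{\dim X}.$$
The numerators on the left generate $\Z$ by Theorem \ref{T1}. The numerators on the right generate $\Z$ by Lemma \ref{one}. Therefore $\Grk R=\dim X=2^k\dim V$.
\end{proof}

\begin{corollary}\label{rect}
Suppose that all Jordan blocks of $\OO$ have size $l$. Then $V$ is a finite-dimensional simple module over the super-Yangian $Y(Q(\frac nl))$, and
$$\Grk(U/J)=2^{\frac n2\left(n-\frac nl\right)}\dim V.$$
If $l=n$, then $\Grk(U/J)$ is a power of $2$.
\end{corollary}

\begin{proof}
We have $\dim\OO=n^2-n^2/l$, and $W_\chi$ is a quotient of $Y(Q(\frac nl))$ by the main theorem of \cite{PS}.

For $l=n$ the simple graded $W_\chi$-modules are classified in \cite{PS2}, and their dimensions are powers of $2$. An ungraded simple module either admits a grading or has half the dimension of a simple graded module.
\end{proof}

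\end{document}
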